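\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{{\mathbf Z}}
\def\N{{\mathbf N}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\P{{\mathcal P}}
\def\q{{\mathfrak q}}
\def\gr{\operatorname{gr}}
\def\Fr{\operatorname{Frac}}
\def\ini{\operatorname{in}}
\def\hgt{\operatorname{ht}}

\begin{document}
\setcounter{tocdepth}{2}
\title{Valuations, completions, and the growth of the value group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Summary}}
\medskip\noindent
Let $R$ be an excellent local domain dominated by a valuation $\nu$ with value group $\Phi$. The first step of Teissier's toric approach to local uniformization is a conjecture: $\nu$ extends to a valuation $\hat\nu$ of a quotient $\hat R/H$ of the completion in such a way that
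$$\gr_\nu R\longrightarrow \gr_{\hat\nu}\hat R/H$$
is scalewise birational, and in particular with the same value group. I prove the following.

\noindent 1) The conjecture fails for $k[x_1,\ldots,x_d]_{(x_1,\ldots,x_d)}$, for every field $k$ of characteristic $p>0$ and every $d\geq4$. It is not even possible to keep the value group.

\noindent 2) It holds in residue characteristic zero, and it holds in all characteristics if $\dim R\leq 3$. In equal characteristic $p$ it always holds up to $p$-power roots.

\noindent 3) It always suffices to make a certain convex subgroup of $\Phi$ divisible by $p$, and for every $\Phi$ this enlargement is the smallest possible.

\tableofcontents

\section{\textbf{Introduction}}

Throughout, $R$ is an excellent local domain with maximal ideal $m$, residue field $k$, field of fractions $K$ and $m$-adic completion $\hat R$. The characteristic exponent of $k$ is $p$, so $p=1$ in characteristic zero. Let $\nu$ be a non trivial valuation of $K$ whose ring $R_\nu$ dominates $R$, with residue field $k_\nu$ and value group $\Phi$. It is \textit{rational} if $k_\nu=k$. The group $\Phi$ has finite rational rank. Its height is $h$ and its convex subgroups are
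$$(0)=\Psi_h\subset\Psi_{h-1}\subset\cdots\subset\Psi_0=\Phi .$$
As usual $\gr_\nu R=\bigoplus_\phi\P_\phi(R)/\P^+_\phi(R)$, where $\P_\phi(R)$ and $\P^+_\phi(R)$ are the ideals of elements of value $\geq\phi$ and $>\phi$.

A \textit{formal extension} of $\nu$ consists of a prime ideal $H$ of $\hat R$ with $H\cap R=(0)$ and a valuation $\hat\nu$ which dominates $\hat R/H$ and induces $\nu$ on $K$. Its value group is written $\hat\Phi$. It is \textit{immediate} if it has the same value group and residue field as $\nu$. It is \textit{scalewise birational} if $\hat\Phi=\Phi$ and, for each $j$, every homogeneous element of $\gr_{\hat\nu}\hat R/H$ with degree in $\Psi_j$ is a quotient of two homogeneous elements of $\gr_\nu R$ with degrees in $\Psi_j$. The case $j=0$ of this condition says that it is immediate.

In [T1] Teissier proposed to uniformize a rational valuation by presenting the ring as a deformation of the toric algebra $\gr_\nu R$. The equations of that deformation exist for complete rings, so the program opens with the assertion that a scalewise birational formal extension exists. This is Proposition 5.19 of [T1], stated without a complete proof for $R$ equicharacteristic, $k$ algebraically closed and $\nu$ rational. Herrera Govantes, Olalla Acosta, Spivakovsky and Teissier conjectured it for all $R$ and $\nu$ ([HOST2], Conjecture 1.1; see also [HOST1]). The weaker request that $\hat\Phi=\Phi$ is Problem B of [T3].

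For valuations of height one the answer is positive and goes back to Zariski and Spivakovsky (see [T1], \S5, [C-G], and [HOST1], \S2). Heinzer and Sally [H-S] studied the uniqueness of extensions to $\hat R$, and Teissier treated rational Abhyankar valuations in [T2], \S7.2. Cutkosky [C] showed that in dimension three the value \textit{semigroup} cannot always be kept, even after blowing up.

The preprint [HOST3] announces, as I understand it, a proof of the conjecture by means of ``tight'' extensions, whose value group is $\Phi$. I have not examined its arguments. Theorem \ref{A}, b) shows that in positive characteristic such extensions need not exist. In characteristic zero I claim no priority for the existence of an extension with the same group; the proof given here is independent of [HOST3].

To state the results, let $s$ be the smallest index $s\leq h-2$ such that $\Psi_s/\Psi_{s+1}$ is not cyclic, and set $\Psi^\sharp=\Psi_s$. If there is no such index, set $\Psi^\sharp=(0)$. Define
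$$\Phi^\sharp=\Phi+\Z[1/p]\,\Psi^\sharp\ \subset\ \Phi\otimes_\Z\Q .$$

\begin{theorem}\label{A}
a) The valuation $\nu$ has a formal extension with $\hat\Phi\subseteq\Phi^\sharp$ and with residue field purely inseparable over $k_\nu$. If $p=1$ or $\Psi^\sharp=(0)$, it has an immediate one.

\noindent b) Let $k$ be any field of characteristic $p>0$ and $\Phi$ any totally ordered abelian group of finite rational rank $r$ with $\Psi^\sharp\neq(0)$. There is a rational valuation with value group $\Phi$, dominating $k[x_1,\ldots,x_{r+2}]_{(x_1,\ldots,x_{r+2})}$, such that $\hat\Phi\supseteq\Phi^\sharp$ for every formal extension of height $h$.
\end{theorem}

\begin{theorem}\label{B}
a) Assume that $R$ is equicharacteristic. There is a formal extension with $\hat\Phi\subseteq\Z[1/p]\Phi$ and the following property. For each $j$ and each homogeneous element $\overline y$ of $\gr_{\hat\nu}\hat R/H$ with degree in $\Z[1/p]\Psi_j$, some power $\overline y^{\,p^n}$ is a quotient of two homogeneous elements of $\gr_\nu R$ with degrees in $\Psi_j$. If $p=1$ this extension is scalewise birational.

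\noindent b) If $\dim R\leq3$, in equal or mixed characteristic, there is a scalewise birational formal extension.
\end{theorem}

\begin{corollary}
a) Scalewise birational formal extensions exist for all $(R,\nu)$ with given $p$ and given dimension $d$ if and only if $p=1$ or $d\leq3$. The same condition is necessary and sufficient for the existence of formal extensions with $\hat\Phi=\Phi$.

\noindent b) Formal extensions with $\hat\Phi=\Phi$ exist for all $(R,\nu)$ with given $p$ and given group $\Phi$ if and only if $\Psi^\sharp$ is $p$-divisible.
\end{corollary}

Indeed, $\Phi^\sharp=\Phi$ if and only if $\Psi^\sharp$ is $p$-divisible. For $d\geq4$ apply Theorem \ref{A}, b) to the lexicographic product $\Phi=G\times\Z$, where $G\subset\R$ is non cyclic of rational rank $d-3$. The smallest case is a valuation with group $\Q\times\Z$ on affine $4$-space. Since $k$ may be algebraically closed, this contradicts Proposition 5.19 of [T1] under its original hypotheses.

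The method is to embed $R_\nu$ in a maximal valuation ring $W$ and to construct a map $\hat R\to W$, starting from the residue field and climbing the chain of prime ideals of $W$. Each step is a lifting problem in a complete valuation ring $O$ of height one. Excellence allows one to lift along nilpotent ideals. If $O$ is not discrete its maximal ideal is idempotent, and the process can only start once a coefficient field has been found in some quotient $O/\pi O$. In characteristic $p$ this may require new $p$-th roots, and Section \ref{counter} shows that the difficulty is real.

Nothing is proved here about local uniformization itself. The results settle the first step of the program of [T1], and say how it has to be modified in positive characteristic.

\section{\textbf{Preliminaries on valued fields}}

I use freely the basic facts on composite valuations, henselizations and completions found in [E-P], and Abhyankar's theorem ([A], Theorem 1). It states that for a valuation birationally dominating a noetherian local domain, the sum of the rational rank and the residual transcendence degree is at most the dimension, and that the value group is finitely generated in case of equality.

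\subsection{The stages of a valuation}\label{stages}
Let $M$ be a valued field of finite height $h$, with valuation ring $W$ and prime ideals $(0)=\q_0\subset\cdots\subset\q_h$. Set
$$W_j=W/\q_j,\qquad M_j=\Fr W_j,\qquad O_j=W_{\q_j}/\q_{j-1}W_{\q_j}\quad(j\geq1).$$
I call $O_1,\ldots,O_h$ the \textit{stages} of $W$. The stage $O_j$ is a valuation ring of height one of $M_{j-1}$ with residue field $M_j$, and $W_{j-1}$ is the inverse image of $W_j$ in $O_j$. If the convex subgroups are numbered as in the introduction, the group of $O_j$ is $\Psi_{j-1}/\Psi_j$.

For a subfield $N\subseteq M_j$ and $l\geq j$, let $N[l]\subseteq M_l$ be the residue field of $N$ for the valuation of $M_j$ with ring $W_{\q_l}/\q_jW_{\q_l}$.

\subsection{Immediate extensions and graded algebras}\label{imm}
An extension $L\subseteq L'$ of valued fields is immediate if and only if every non zero element of $L'$ has the form $a(1+\epsilon)$ with $a\in L$ and $\epsilon$ of positive value. If $L$ and $L'$ are the fields of fractions of subrings $S\subseteq T$ of the valuation ring, this says that every homogeneous element of $\gr T$ is a quotient of two homogeneous elements of $\gr S$.

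Consider a formal extension with $\hat\Phi=\Phi$. Let $P_j\subset R$ and $\hat P_j\subset\hat R$ be the prime ideals of elements whose value is not in $\Psi_j$. By the remark above, the extension is scalewise birational if and only if, for every $j$, the field $\Fr(\hat R/\hat P_j)$ is immediate over $\Fr(R/P_j)$ for the residual valuation.

The next lemma is the well known argument in height one.

\begin{lemma}\label{dense}
Let $T$ be a noetherian local domain dominated by a valuation of height at most one, and let $S\subseteq T$ be a subring which is dense for the $m_T$-adic topology. Then $\Fr T$ is immediate over $\Fr S$.
\end{lemma}
\begin{proof}
Let $0\neq y\in T$. The ideal $m_T$ is finitely generated and the value group is archimedean, so for large $n$ all elements of $m_T^n$ have value greater than that of $y$. Choose $a\in S$ with $y-a\in m_T^n$.
\end{proof}

\subsection{Maximal fields}\label{max}
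A valued field is \textit{maximal} if it has no proper immediate extension. Every valued field has a maximal immediate extension [Kr]. Given a group $\Phi\subseteq\Phi'\subseteq\Phi\otimes\Q$ and an algebraic extension $k'$ of $k_\nu$, there is therefore a maximal extension of $(K,\nu)$ with group $\Phi'$ and residue field $k'$: first reach $\Phi'$ and $k'$ by adjoining roots one at a time (see [Ku], \S2).

A valuation ring $W$ is maximal if and only if every family of cosets $a_i+I_i$ of ideals of $W$ which meet pairwise has a common point ([Ka], Theorem 4; [F-S], Chap. II, \S6). This property passes to quotients. It also passes to a localization $W_\q$, because the proper ideals of $W_\q$ are ideals of $W$, and their cosets, if they meet pairwise, lie in one translate of $\q$. Hence \textit{the stages of a maximal valuation ring are maximal, and in particular complete}.

\begin{lemma}\label{frob}
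Let $O$ be a maximal valuation ring whose residue field is perfect of characteristic $p>0$ and whose value group is $p$-divisible. Then every element of $O/pO$ is a $p$-th power.
\end{lemma}
\begin{proof}
Fix $a\in O$. For $c\in O$ consider the ideals $J_c=(a-c^p,p)O$ and $I_c=\{y\in O\mid y^p\in J_c\}$. If $J_{c'}\subseteq J_c$, then $(c'-c)^p\equiv c'^p-c^p\equiv0 \bmod J_c$, so that $c'\in c+I_c$. Thus the cosets $c+I_c$ meet pairwise. Let $b$ be a common point. Then $u=a-b^p$ lies in every $J_c$.

Suppose that $u\notin pO$. The hypotheses provide $y\in O$ such that $u-y^p$ has greater value than $u$. Both generators of $J_{b+y}=(u-y^p,p)O$ then have greater value than $u$, which contradicts $u\in J_{b+y}$.
\end{proof}

\section{\textbf{Lifting along the formal fibers}}

\subsection{One stage}
Let $A\to B$ be a flat local homomorphism of noetherian local rings whose closed fiber is geometrically regular. By [EGA], $0_{\rm IV}$, 19.7.1 and 22.5.8, it is formally smooth in the following sense. If $C$ is an $A$-algebra killed by a power of $m_A$ and $I\subset C$ is an ideal of square zero, every $A$-homomorphism $B\to C/I$ which kills a power of $m_B$ lifts to an $A$-homomorphism $B\to C$.

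\begin{definition}
A valuation ring $O$ of height one is \textit{admissible} if it is complete and satisfies one of the following conditions:

\noindent i) it is discrete;

\noindent ii) its residue field has characteristic zero;

\noindent iii) its residue field has characteristic $p>0$ and every element of $O/pO$ is a $p$-th power.
\end{definition}

\begin{lemma}\label{lift}
Let $A\to B$ be as above, with residue fields $k_A\subseteq k_B$. Let $O$ be a complete valuation ring of height one with residue field $\kappa$, let $f\colon A\to O$ be a local homomorphism, and let $g\colon B\to\kappa$ be an $A$-homomorphism with kernel $m_B$. If $O$ is admissible, or if $k_A=k_B$, then $g$ lifts to an $A$-homomorphism $B\to O$.
\end{lemma}
\begin{proof}
Since $m_A$ is finitely generated, there is a non zero $\pi$ in the maximal ideal of $O$ with $f(m_A)\subseteq\pi O$. If $O$ is discrete, take a uniformizer. The ring $C=O/\pi O$ is a $k_A$-algebra. Its maximal ideal consists of nilpotent elements, so it is henselian.

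I claim that $g$ lifts to an $A$-homomorphism $g_1\colon B\to C$ killing $m_B$. This is clear if $k_A=k_B$, and in case i), where $C=\kappa$. In cases ii) and iii) it suffices to find a subfield of $C$ which contains $k_A$ and maps onto $\kappa$. As in the classical construction of coefficient fields, let $E$ be a maximal subfield of $C$ containing $k_A$.

An element of $\kappa$ transcendental over $E$ would have a lift generating a larger subfield. By Hensel's lemma, so would an element which is separable algebraic over $E$ and not in $E$. Thus $\kappa$ is purely inseparable over $E$, which settles case ii). In case iii) we have $p\in\pi O$, so every $b\in E$ has a $p$-th root in $C$. If $b\notin E^p$, the field $E[X]/(X^p-b)$ then embeds in $C$ over $E$, against maximality. Hence $E$ is perfect and maps onto $\kappa$. This proves the claim.

Suppose that $g_n\colon B\to O/\pi^nO$ lifts $g_1$. It kills $m_B^n$, so by formal smoothness it lifts to $g_{n+1}\colon B\to O/\pi^{n+1}O$. The limit of the $g_n$ maps $B$ to $\varprojlim O/\pi^nO=O$.
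\end{proof}

\subsection{All the stages}
I keep the notations of subsection \ref{stages}. For a map $f$ with values in $W$, I write $f_j$ for its composition with $W\to W_j$.

\begin{proposition}\label{ext}
Let $S$ be an excellent local ring and $f\colon S\to W$ a local homomorphism. For $0\leq j\leq h$ let $N_j\subseteq M_j$ be a subfield containing $f_j(S)$. Assume that for each $j\geq1$:

\noindent a) $N_j\subseteq N_{j-1}[j]$;

\noindent b) the ring $O_j\cap N_{j-1}$ is a field, or it is admissible, or it is complete and $\ker f_j=m_S$.

\noindent Then $f$ extends to a local homomorphism $\hat f\colon\hat S\to W$ with $\hat f_j(\hat S)\subseteq N_j$ for all $j$.
\end{proposition}
\begin{proof}
By descending induction I construct extensions $\hat f_j\colon\hat S\to W_j\cap N_j$ of $f_j$, each one lifting the previous one. For $j=h$ take $\hat S\to S/m_S\to M_h$.

Given $\hat f_j$ with $j\geq 1$, let $Q$ be its kernel and $P=Q\cap S=\ker f_j$. By excellence the map $A=S_P\to B=\hat S_Q$ is flat with geometrically regular fibers. If $P=m_S$, then $Q=m_S\hat S$ and $k_A=k_B$. The ring $O=O_j\cap N_{j-1}$ has residue field $\kappa=N_{j-1}[j]$. The map $f_{j-1}$ extends to a local homomorphism $A\to O$, and by a) the map $\hat f_j$ extends to an $A$-homomorphism $g\colon B\to\kappa$ with kernel $m_B$.

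The map $g$ lifts to an $A$-homomorphism $B\to O$, trivially if $O$ is a field and by Lemma \ref{lift} otherwise. Let $\hat f_{j-1}$ be the restriction of this lift to $\hat S$. Its image lies in the inverse image of $W_j$ in $O_j$, which is $W_{j-1}$.

Finally $\hat f=\hat f_0$ is local because it lifts $\hat f_h$.
\end{proof}

When $M$ is a valued extension of $K$ and $f$ is the inclusion of $R$ in $W$, the ideal $H=\ker\hat f$ and the restriction of the valuation of $M$ to $\hat R/H$ form a formal extension of $\nu$.

\begin{proof}[Proof of Theorem \ref{A}, a)]
Let $M$ be a maximal extension of $K$ with value group $\Phi^\sharp$, whose residue field is $k_\nu$ if $\Psi^\sharp=(0)$ and the perfect closure of $k_\nu$ otherwise. Its stages are complete. I show that $O_j$ is admissible for $j<h$. Since $\ker f_h=m$, Proposition \ref{ext} with $N_j=M_j$ then gives the result.

If $\Psi^\sharp=(0)$, the stages $O_j$ with $j<h$ are discrete. Otherwise $\Phi^\sharp/\Z[1/p]\Psi_s=\Phi/\Psi_s$, so $O_j$ is discrete for $j\leq s$ and has a $p$-divisible group for $j>s$.

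Let $j>s$ and suppose that $M_j$ is perfect, as it is for $j=h$. Then $O_j$ is admissible: this is condition ii) if $M_j$ has characteristic zero, and Lemma \ref{frob} otherwise. Moreover $M_{j-1}$ is perfect, because either it has characteristic zero or $pO_j=0$ and Lemma \ref{frob} applies. Descending induction ends the proof.
\end{proof}

\subsection{Behavior under blowing up}
Let $\mathcal T$ be the directed set of local rings $R'$ which are essentially of finite type over $R$, dominated by $R_\nu$, and such that $R\subseteq R'\subseteq R_\nu$. The extension just constructed can be made for all of them at once.

\begin{proposition}\label{tree}
With $W$ as in the preceding proof, there are local homomorphisms $\hat R'\to W$ for $R'\in\mathcal T$, extending the inclusions of the $R'$ and compatible with the maps $\hat R'\to\hat R''$.
\end{proposition}
\begin{proof}
For each $\gamma\in\nu(R\setminus\{0\})$ choose $b_\gamma\in R$ of value $\gamma$, and divide a finite set of generators of $\P_\gamma(R)$ by $b_\gamma$. Since $\Phi$ is countable, these quotients form a sequence $y_1,y_2,\ldots$ in $R_\nu$. Let $R_n$ be the localization of $R[y_1,\ldots,y_n]$ at the center of $\nu$. If $a,b\in R$ and $\nu(a)\geq\nu(b)=\gamma$, then for large $n$ the ring $R_n$ contains $a/b_\gamma$ and the unit $b/b_\gamma$. Thus $R_\nu=\bigcup R_n$, the $R_n$ are cofinal in $\mathcal T$, and it suffices to treat them.

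Suppose that $\hat R_n\to W$ is given. It induces a map $\hat R_n\otimes_{R_n}R_{n+1}\to W$. Let $S$ be the localization of this tensor product at the inverse image of the maximal ideal of $W$. The ring $S$ is excellent. We have $S/m_{R_n}^iS=R_{n+1}/m_{R_n}^iR_{n+1}$ for all $i$, so $\hat S=\hat R_{n+1}$. Apply Proposition \ref{ext} to $S\to W$.
\end{proof}

\section{\textbf{Scalewise birationality}}

\subsection{Subfields closed by stages}
In this subsection $R$ is equicharacteristic. Let $M$ be a maximal extension of $K$ with group $\Z[1/p]\Phi$, whose residue field is the perfect closure of $k_\nu$. The perfect closure of $M$ is immediate over $M$, so $M$ and all the $M_j$ are perfect.

Say that a subfield $N\subseteq M_j$ is \textit{closed by stages} if for $j\leq l<h$ the field $N[l]$ is closed in $M_l$ for the topology defined by $O_{l+1}$. This is a relative form of Ribenboim's ``complet par \'etages'' [Ri]. The field $M$ is closed by stages, and if $N$ is, so are the $N[l]$. Each ring $O_{l+1}\cap N[l]$ is then a field or is complete of height one. Consequently $N$ is henselian for each of the composite valuations with residue field $N[l]$.

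\begin{lemma}\label{sub}
Let $L\subseteq N'\subseteq M_j$ be perfect fields, with $N'$ closed by stages. There is a perfect field $N$ with $L\subseteq N\subseteq N'$ which is closed by stages and immediate over $L$.
\end{lemma}
\begin{proof}
By Zorn's lemma choose $N$ maximal among the intermediate fields which are immediate over $L$. The value group of $L$ is $p$-divisible and its residue field is perfect. Hence the perfect closure of $N$ is still immediate over $L$, and $N$ is perfect.

Let $j\leq l<h$ and let $\xi$ belong to the closure of $N[l]$ in $M_l$. Then $\xi\in N'[l]$, and by density $N[l](\xi)$ is immediate over $N[l]$ for the valuation of $W_l$. Let $\mu$ be the valuation of $M_j$ with residue field $M_l$. Choose a lift $\tilde\xi\in N'$ of $\xi$ as follows.

If $\xi$ is transcendental over $N[l]$, take any lift. Then $\mu$ is a Gauss valuation on $N(\tilde\xi)$. If $\xi$ is algebraic, it is separable because $N[l]$ is perfect. Lift its minimal polynomial to a monic polynomial over $N$, and let $\tilde\xi\in N'$ be the root given by Hensel's lemma. Then $[N(\tilde\xi):N]\leq[N[l](\xi):N[l]]$.

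In both cases $N(\tilde\xi)$ has the same $\mu$-value group as $N$, and its $\mu$-residue field is $N[l](\xi)$. It is therefore immediate over $N$ for the valuation of $W_j$. By maximality $\tilde\xi\in N$, so $\xi\in N[l]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, a)]
Let $f\colon R\to W$ be the inclusion, and let $L_j\subseteq M_j$ be the perfect closure of $\Fr f_j(R)$. Put $N_0=M$, which is immediate over $L_0$. For $j=1,\ldots,h$ in turn, let $N_j$ be given by Lemma \ref{sub} applied to $L_j\subseteq N_{j-1}[j]$. Each $O_j\cap N_{j-1}$ is a field or is complete with a perfect field of fractions, hence admissible. Proposition \ref{ext} gives $\hat f\colon\hat R\to W$ with $\hat f_j(\hat R)\subseteq N_j$.

Let $y\in\hat R$ have its value in $\Z[1/p]\Psi_j$, so that $\hat f_j(y)\neq0$. Since $N_j$ is immediate over $L_j$, there are $n\geq0$ and $a,b\in R\setminus\ker f_j$ such that $\hat f_j(y^{p^n}b)/f_j(a)$ has residue $1$ in $M_h$. Then $\nu(a),\nu(b)\in\Psi_j$ and $(\ini y)^{p^n}\ini b=\ini a$.
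\end{proof}

\subsection{Rings of dimension at most three}

\begin{lemma}\label{dimtwo}
Let $S$ be an excellent local domain of dimension two, dominated by a valuation $\mu$ of height two of its field of fractions. Every formal extension $\hat\mu$ of $\mu$ is immediate.
\end{lemma}
\begin{proof}
By Abhyankar's theorem $\hat\mu$ has height two. Let $\mu'$ and $\hat\mu'$ be the valuations of height one with which $\mu$ and $\hat\mu$ are composed. Choose $a\in\Fr S$ with $\mu(a)>0$ and $\mu'(a)=0$, and let $S'$ be the normalization of $S[a]$ localized at the center of $\mu$. It is excellent, normal, and of dimension at most two. The center $P'$ of $\mu'$ in $S'$ is non zero and does not contain $a$. Thus it has height one and $S'_{P'}$ is the ring of $\mu'$.

Let $T$ be the localization of $\hat S\otimes_SS'$ at the center of $\hat\mu$. It is noetherian, the map $S'\to T$ is flat with regular fibers, and $\hat T=\hat S'$. The center $Q'$ of $\hat\mu'$ in $T$ lies over $P'$, so it is neither maximal nor, by flatness, minimal. Hence it has height one and is minimal over $P'T$. Since the fiber is regular, $T_{Q'}$ is a discrete valuation ring with the same uniformizer as $S'_{P'}$.

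This uniformizer is not killed by the map from $T_{Q'}$ to the ring of $\hat\mu'$. That map is therefore injective and birational, hence an isomorphism. So $\hat\mu'$ has the same group as $\mu'$, and its residue field is $\Fr(T/Q')$. By Lemma \ref{dense} this field is immediate over $\Fr(S'/P')$ for the residual valuation.
\end{proof}

\begin{lemma}\label{dimthree}
If $\dim R\leq3$, the valuation $\nu$ has an immediate formal extension.
\end{lemma}
\begin{proof}
The henselization of $R$ maps to that of $R_\nu$, which is an immediate extension of $R_\nu$. Its image is an excellent henselian local domain ([EGA], IV, 18.7.6) whose completion is a quotient of $\hat R$. We may thus assume that $R$ is henselian. By Theorem \ref{A}, a) we may also assume that $\Psi^\sharp\neq(0)$.

If $h=3$, Abhyankar's theorem gives $\Phi\simeq\Z^3$ with cyclic successive quotients, which is excluded. So $h=2$, and the valuation $\nu'$ with group $\Phi/\Psi_1$ is not discrete. Let $P$ be its center and $\kappa'$ its residue field. If $P=m$, apply Proposition \ref{ext} to a maximal immediate extension $M$ of $K$, with $N_j=M_j$.

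Otherwise $\hgt P\leq2$. Apply Abhyankar's theorem to $A=R_P$ and the non discrete valuation $\nu'$. It shows that $\hgt P=2$ and that $\kappa'$ is algebraic over $\lambda=\Fr(R/P)$. In particular $\dim R/P=1$.

The normalization $D$ of $R/P$ is an excellent henselian discrete valuation ring, finite over $R/P$. Hence $\hat R/P\hat R\subseteq\hat D$ is a domain, with field of fractions $\ell=\Fr\hat D$. The extension $\ell/\lambda$ is separable by excellence, and $\lambda$ is separably closed in $\ell$ because $D$ is henselian. So $\ell/\lambda$ is a regular field extension.

The ring $B=\hat R_{P\hat R}$ is faithfully flat over $A$, and $B/m_AB=\ell$. Filter it by the ideals $\P_\phi(A)B$, where the $\P_\phi(A)$ are the valuation ideals of $\nu'$. Each $\P_\phi(A)$ contains a power of $m_A$, so it is contained in only finitely many others. Thus every element of $B$ outside $H'=\bigcap_\phi\P_\phi(A)B$ has a well defined order. By flatness the graded ring of the filtration is $\gr_{\nu'}A\otimes_\lambda\ell$, which is a domain since $\ell/\lambda$ is regular. Therefore $H'$ is prime, and the order defines a valuation $\hat\nu'$ of $B/H'$ extending $\nu'$, with the same group.

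The residue field of $\hat\nu'$ consists of the homogeneous fractions of degree zero in this graded ring. It is $\kappa'\otimes_\lambda\ell$, a domain algebraic over $\ell$ and hence a field. The residual valuation $\overline\nu$ of $\kappa'$ has height one and induces on $\lambda$ the valuation of $D$. The completion of $(\kappa',\overline\nu)$ therefore contains $\ell$, and the field $\kappa'\otimes_\lambda\ell$ embeds in it. This gives an immediate extension of $\overline\nu$ to $\kappa'\otimes_\lambda\ell$ which dominates $\hat D$. Its composition with $\hat\nu'$ is the required formal extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, b)]
Take an immediate formal extension, and apply the criterion of subsection \ref{imm}. It holds for $j=0$. For $j\geq1$ the residual valuation of $\hat R/\hat P_j$ is a formal extension of that of $R/P_j$, with values in $\Psi_j$. If its height is at most one, Lemma \ref{dense} applies.

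Otherwise $\dim R/P_j\geq2$. Since $P_j\neq(0)$, we get $\dim R/P_j=2$ and $\hgt P_j=1$. By Abhyankar's theorem for $R_{P_j}$, the residue field of the valuation with group $\Phi/\Psi_j$ is algebraic over $\Fr(R/P_j)$. So the residual valuation of $R/P_j$ has the same height as $\Psi_j$, necessarily two, and Lemma \ref{dimtwo} applies.
\end{proof}

\section{\textbf{Valuations whose group must grow}}\label{counter}

Subsections \ref{field} to \ref{obstruction} prove Theorem \ref{A}, b). The field $k$ has characteristic $p>0$. Put $\Psi=\Psi_s=\Psi^\sharp$ and $\Delta=\Psi_{s+1}\neq(0)$. Identify $\Psi/\Delta$ with a subgroup of $\R$, which is dense since it is not cyclic, and let $\rho\colon\Psi\to\R$ be the resulting map.

The idea is to use a series $w_0\in k[[x]]$ which, up to a polynomial, is a $p^n$-th power in $k[[x]]$ for every $n$. The field $K$ will contain an element $\xi_0$ infinitely close to $w_0$ which has this property only approximately, with errors tending to zero in $\Psi/\Delta$. In the completion the errors are forced to be the values of $p^n$-th powers. Towers of this kind are familiar from MacLane's examples of separable extensions without a separating transcendence basis, and of valued fields which are not power series fields ([McL1], [McL2]).

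\subsection{A valued field of infinite type}\label{field}
Choose positive elements $\gamma_1,\ldots,\gamma_r\in\Phi$ forming a basis of $\Phi\otimes\Q$, such that $\gamma_1,\ldots,\gamma_{r'}$ form a basis of $\Delta\otimes\Q$ and $\gamma_1\in\Delta\setminus\Psi_{s+2}$. The multiples of $\gamma_1$ are then cofinal in $\Delta$. Give $E_0=k(x_1,\ldots,x_r)$ the monomial valuation with $\nu(x_i)=\gamma_i$, and write $x=x_1$.

The countable group $\Phi$ is the union of a chain $\Phi_0=\bigoplus\Z\gamma_i\subseteq\Phi_1\subseteq\cdots$ in which each step is trivial or of prime index. Suppose that $E_n$ has group $\Phi_n$ and residue field $k$, and that $\Phi_{n+1}=\Phi_n+\Z\gamma$, with $\gamma>0$ and prime index $l$. Choose $b\in E_n$ of value $l\gamma$, and obtain $E_{n+1}$ by adjoining a root of $X^l-bX-b$. For any extension of $\nu$ this root has value $\gamma$. So the polynomial is irreducible, and it is separable since its derivative is not zero. The field $E_{n+1}$ has group $\Phi_{n+1}$ and residue field $k$. For a trivial step put $E_{n+1}=E_n$. The union $E=\bigcup E_n$ is separable algebraic over $E_0$, with group $\Phi$ and residue field $k$.

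Let $\nu'$ be the valuation of $E$ with group $\Phi/\Delta$ with which $\nu$ is composed. Its residue field $\overline E$ is algebraic over $k(x_1,\ldots,x_{r'})$ and carries the residual valuation $\overline\nu$, with group $\Delta$. The powers of $x$ tend to zero in $\overline E$, so the completion of $\overline E$ contains $k[[x]]$. For $n\geq0$ set
$$q_n=p^{n+1},\qquad a_n=q_0q_1\cdots q_{n-1}\quad(a_0=1),\qquad w_n=\sum_{i\geq n}x^{a_i/a_n}\in k[[x]].$$
These series satisfy
\begin{equation}\label{w}
w_n=x+w_{n+1}^{q_n}.
\end{equation}

\begin{lemma}\label{transc}
Each $w_n$ is transcendental over $\overline E$.
\end{lemma}
\begin{proof}
Since $w_0\in k[x,w_n]$, it suffices to treat $w_0$. Suppose that $G(w_0)=0$, where $G\in k[x_1,\ldots,x_{r'}][X]$ is non zero and has degree $d$ in $X$. Put $t_n=\sum_{i\leq n}x^{a_i}$. For large $n$ the polynomial $G(t_n)$ is not zero. Its degree in $x$ is at most $da_n$ plus a constant, and its degrees in the other variables are bounded. Hence $\overline\nu(G(t_n))\leq(da_n+c)\gamma_1$ for some integer $c$ independent of $n$. But $G(t_n)=G(t_n)-G(w_0)$ has value at least $a_{n+1}\gamma_1=q_na_n\gamma_1$. This is absurd for large $n$.
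\end{proof}

Choose a sequence $(\psi_n)_{n\geq0}$ in $\Psi$ in which every element of $\Psi$ occurs infinitely often. Since $q_n\rho(\Psi)$ is dense in $\R$, we can choose
\begin{equation}\label{beta}
\beta_n\in\psi_n+q_n\Psi\quad\hbox{such that }a_n\rho(\beta_n)\hbox{ decreases strictly to }0.
\end{equation}
Choose $e_n\in E$ with $\nu(e_n)=\beta_n$; then $\nu'(e_n)>0$. Let $F$ be the union of the tower of rational function fields $E(\xi_0)\subset E(\xi_1)\subset\cdots$ defined by
\begin{equation}\label{xi}
\xi_n=x+e_n+\xi_{n+1}^{q_n}.
\end{equation}

Give $E(\xi_n)$ the Gauss extension of $\nu'$ with respect to $\xi_n$. By Lemma \ref{transc} its residue field can be identified with $\overline E(w_n)$, the residue of $\xi_n$ being $w_n$. By (\ref{w}) and (\ref{xi}), the residue of $\xi_n$ in $\overline E(w_{n+1})$ is also $w_n$, which is transcendental over $\overline E$. So these valuations and identifications are compatible. They define a valuation $\nu'$ of $F$ with group $\Phi/\Delta$ and residue field $\overline F=\bigcup\overline E(w_n)$.

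The field $\overline F$ lies in the completion of $\overline E$, so $\overline\nu$ has an immediate extension to it. Composing, we obtain a valuation $\nu$ of $F$ with group $\Phi$ and residue field $k$. By construction
\begin{equation}\label{close}
\nu\Bigl(\xi_0-\sum_{i<n}x^{a_i}\Bigr)=a_n\gamma_1\qquad\hbox{for all }n\geq0.
\end{equation}

\subsection{A dense field of rational functions}
The next lemma replaces $F$ by a finitely generated field, at the cost of one variable. It is a variant of constructions of MacLane--Schilling [McL-S] and Kuhlmann [Ku] which does not require separability.

\begin{lemma}\label{gen}
Let $F$ be a field with a non trivial valuation $\nu$ of finite height, and let $\hat F$ be its completion. Assume that $F$ is the union of an increasing sequence $(F_n)$ of simple finite extensions of a subfield $K_0$. Then $K_0(z)$ is dense in $\hat F$ for some $z\in\hat F$.
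\end{lemma}
\begin{proof}
Let $(\alpha_n)$ be an increasing cofinal sequence in the value group. I construct primitive elements $z_n$ of $F_n$ over $K_0$ and nested balls
$$B_n=\{y\in\hat F\mid\nu(y-z_n)\geq\delta_n\},\qquad\delta_n\geq\alpha_n.$$
Start with any primitive element $z_0$. Given $z_0,\ldots,z_n$, write $z_i=G_{i,n}(z_n)$ for $i\leq n$, with $G_{i,n}\in K_0[X]$. Choose $\delta_n$ larger than $\alpha_n$ and the previous $\delta_i$, and so large that $\nu(G_{i,n}(y)-z_i)\geq\alpha_n$ for all $y\in B_n$ and $i\leq n$.

Let $\theta$ be a primitive element of $F_{n+1}$. The values of $K_0$ are cofinal in those of $F$, so infinitely many of the elements $z_n+\epsilon\theta$ with $\epsilon\in K_0$ lie in $B_n$. A simple finite extension has finitely many intermediate fields, and a proper intermediate field of $F_{n+1}/K_0$ contains at most one of these elements. So one of them is primitive; call it $z_{n+1}$.

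The limit $z$ of the $z_n$ lies in every $B_n$. Thus $G_{i,n}(z)$ tends to $z_i$ as $n$ tends to infinity, and the closure of $K_0(z)$ contains every $F_i$.
\end{proof}

Take $K_0=E_0(\xi_0)$. Choose an increasing sequence of indices $i_n$ such that $E_{i_n}$ contains $e_0,\ldots,e_{n-1}$. Then $F$ is the increasing union of the fields $F_n=E_{i_n}(\xi_n)$. Each $F_n$ is finite over $K_0$ and is generated by one separable element together with $\xi_n$, so it is a simple extension. Let $K=K_0(z)$ be given by Lemma \ref{gen}. After multiplying $z$ by an element of $K_0$ we may assume that $\nu(z)>0$.

By density, $K$ has the same value group and residue field as $F$, both for $\nu$ and for the non trivial valuation $\nu'$. The $\nu'$-residue field of $K_0$ is contained in $\overline E(w_0)$, and $[\overline E(w_n):\overline E(w_0)]=a_n$ is unbounded. Therefore $K$ is not finite over $K_0$, and $z$ is transcendental over $K_0$. Consequently
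$$R=k[x_1,\ldots,x_r,\xi_0,z]_{(x_1,\ldots,x_r,\xi_0,z)}$$
is the local ring of affine $(r+2)$-space at the origin. It is dominated by the rational valuation $\nu$ of $K$, whose group is $\Phi$.

\subsection{The obstruction}\label{obstruction}
\begin{proof}[End of the proof of Theorem \ref{A}, b)]
Put $\eta_0=\xi_0$. For $n\geq1$ choose, by density, $\eta_n\in K$ with $\nu(\eta_n-\xi_n)>\max(\beta_{n-1},\beta_n)$. By (\ref{xi}), the element
$$e'_n=\eta_n-x-\eta_{n+1}^{q_n}=e_n+(\eta_n-\xi_n)-(\eta_{n+1}-\xi_{n+1})^{q_n}$$
of $K$ has value $\beta_n$.

Let $(H,\hat\nu)$ be a formal extension of height $h$. The series $w_n$ belong to $k[[x]]\subset\hat R$, so we may form $d_n=\eta_n-w_n$ in $\Fr(\hat R/H)$. By (\ref{w}) we have $d_n-d_{n+1}^{q_n}=e'_n$. Raising these equalities to the powers $a_n$ and adding them gives
\begin{equation}\label{tele}
d_n^{a_n}=d_0-\sum_{i<n}(e'_i)^{a_i}.
\end{equation}
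By (\ref{beta}) the sum on the right has value $a_{n-1}\beta_{n-1}$.

The difference $w_0-\sum_{i<n}x^{a_i}$ lies in $x^{a_n}\hat R$, so (\ref{close}) gives $\hat\nu(d_0)\geq a_n\gamma_1$ for all $n$. Thus $\hat\nu(d_0)$, which may be infinite, exceeds every element of the convex hull $\hat\Delta$ of $\Delta$ in $\hat\Phi$. Since $\hat\Phi$ has height $h$, its convex subgroups are the convex hulls of the $\Psi_j$. In particular, if $\hat\Psi$ is the hull of $\Psi$, the group $\hat\Psi/\hat\Delta$ is archimedean. Hence $c\,\hat\nu(d_0)\geq\beta_0$ for some integer $c\geq1$. By (\ref{beta}), for large $n$ we have $c\,a_{n-1}\beta_{n-1}<\beta_0$, and so $a_{n-1}\beta_{n-1}<\hat\nu(d_0)$.

For such $n$, equation (\ref{tele}) gives $a_n\hat\nu(d_n)=a_{n-1}\beta_{n-1}$, that is,
$$\beta_{n-1}=p^n\,\hat\nu(d_n).$$
By (\ref{beta}) it follows that $\psi_{n-1}\in p^n\hat\Phi$ for all large $n$. Every element of $\Psi$ occurs infinitely often among the $\psi_n$. Hence $\Z[1/p]\Psi\subseteq\hat\Phi$, and $\Phi^\sharp\subseteq\hat\Phi$.
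\end{proof}

\begin{remark}
Blowing up does not remove the obstruction. For $R'\in\mathcal T$, a formal extension of height $h$ relative to $R'$ restricts to one relative to $R$, so its group also contains $\Phi^\sharp$.
\end{remark}

\subsection{Examples concerning the scalewise condition}
The last examples show that some natural strengthenings of the positive results are false. Let $k$ be a field and let $w\in xk[[x]]$ be transcendental over $k(x)$.

Embed $K=k(x,\xi,u,t)$ in $k((x))((u))((t))$ by $\xi\mapsto w$. This defines a rational valuation with lexicographic group $\Phi=\Z^3$, where
$$\nu(t)=(1,0,0),\qquad\nu(u)=(0,1,0),\qquad\nu(x)=(0,0,1).$$
Let $R$ be the localization of $k[x,u^2,t,tu,t\xi]$ at the center of $\nu$. For $y$ equal to $\xi$, $\xi+u$ or $\xi^p+u$, let $R_y$ be the localization of $R[y]$ at the center of $\nu$. All these rings have dimension four and field of fractions $K$.

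The field of fractions of $R_y/P_1$ is $k(x,y,u^2)$, and the $u$-adic valuation is trivial on $k(x,y)$. So in a scalewise birational formal extension for $R_y$, \textit{no element of $\hat R_y$ has a value of the form $(0,1,*)$}. On the other hand, in any formal extension with group $\Phi$ the value of $\xi-w$ exceeds $\Psi_2$, as in subsection \ref{obstruction}.

\begin{example}
Let $k$ have characteristic $p>0$ and take $y=\xi^p+u$. In any formal extension with group $\Phi$, the element $y-w^p=u+(\xi-w)^p$ of $\hat R_y$ has value $(0,1,0)$. So there is no scalewise birational formal extension for $R_y$, although Theorem \ref{A}, a) provides an immediate one.
\end{example}

\begin{example}
Conjecture 1.1 of [HOST1] asks for compatible formal extensions which are scalewise birational for all $R'\in\mathcal T$ simultaneously. This fails in every characteristic. In such a system, the elements $\xi-w\in\hat R_\xi$ and $\xi+u-w\in\hat R_{\xi+u}$ have values exceeding $\Psi_2$ and differ by $u$. So one of them has a value of the form $(0,1,*)$, which is impossible. In characteristic zero the statement becomes true when ``scalewise birational'' is replaced by ``immediate'', by Proposition \ref{tree}.
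\end{example}

\begin{example}
The graded algebra of a scalewise birational extension is not determined by $(R,\nu)$; compare the uniqueness clause in [T1], Proposition 5.19. Take now $R=k[x,t,y]_{(x,t,y)}$, and for $c\in\{0,1\}$ map $\hat R$ to $k((x))[[t]]$ by $y\mapsto tw+ct^2/x$. In both cases $y/t$ has residue $w$, so the two maps induce the same valuation on $R$, with group $\Z^2$. Both formal extensions are scalewise birational, since they are immediate and $\hat R/\hat P_1=k[[x]]$. The semigroup of values is $\N^2$ for $c=0$, and it contains $(2,-1)$ for $c=1$.
\end{example}

\end{document}
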